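\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EX}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\Coin}{\textsf{Coin}}
\newcommand{\Free}{\textsf{Free}}
\newcommand{\Test}{\textsf{Test}}
\newcommand{\Scout}{\textsf{Scout}}
\newcommand{\alg}[1]{\begin{center}\fbox{\parbox{0.95\linewidth}{#1}}\end{center}}

\title{Simulating multi-pass turnstile graph streams with sublinear queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

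\begin{document}
\maketitle

\begin{abstract}
Graph algorithms that use degree queries, neighbor queries, pair queries and uniform edge samples are routinely turned into multi-pass streaming algorithms. We prove a converse for turnstile streams with edge multiplicities. It holds for all graphs, with no bound on the degrees or the arboricity.

Consider any graph problem whose answer is unaffected by renaming vertices and by adding isolated vertices and edges. If it can be solved with $p$ passes and $s$ bits of space on turnstile streams of polynomial length, then for every fixed $\delta>0$ it can be solved with $O^*((ps)^{2+\delta})$ queries. The exponent $2$ is optimal, already on forests, and it drops to $1$ on bounded-degree graphs. The simulation needs only approximate degrees, which a streaming algorithm can supply, so the two models are polynomially equivalent.

As a result, every query lower bound for such a problem is a lower bound on passes times space. The simulation works graph by graph, so it also preserves promises and the guarantees of testable algorithms. Along the way we show that multi-pass turnstile algorithms for problems about the support of a vector can be replaced by group testing, with nearly linear overhead.
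\end{abstract}

\tableofcontents

\section{Introduction}

Two models are commonly used for computing on a graph that is too large to store. In the \emph{augmented query model}, an algorithm samples uniform edges and asks degree, neighbor and pair queries. In the \emph{streaming model}, it reads the whole input a few times, with little memory. A query can be answered in one pass, so query algorithms yield streaming algorithms~\cite{FP}. The multi-pass algorithms for counting arbitrary subgraphs~\cite{AKK,FP} were obtained in this way. So was the streaming version of the testable triangle counter of Eden, Rubinfeld and Vasilyan~\cite{ERV}.

Much less is known about the opposite direction. A streaming algorithm sees every edge and can hash or sketch the entire graph, so it has no evident reason to behave like a local exploration. Eden, Rubinfeld and Vasilyan point out that their query lower bound does not carry over to streams. Fei, Minzer and Wang~\cite{FMW1,FMW2} found that the two models have the same approximation thresholds for constraint satisfaction problems. Their proofs analyze particular hard distributions over bounded-degree instances. This leaves a basic question: \emph{does every small-space graph streaming algorithm come from a query algorithm?}

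\subsection{Our Contribution}

We give a positive answer for turnstile streams with multiplicities, the dynamic graph stream model of~\cite{AGM,AKLY}. Edges on the vertex set $[N]$ are inserted and deleted, and the input graph consists of the pairs whose final count is positive. Let $G^{+r}$ denote $G$ together with $r$ new isolated edges. Copies of a graph are taken up to isolated vertices, and $O^*(\cdot)$ hides factors polylogarithmic in $N$.

\begin{theorem}[Simulating streams by queries]\label{thm:main}
There is an absolute constant $c_1$ for which the following holds. Let $1\le r\le m$, let $N/\log^2N\ge c_1m$, and let $1/\log N\le\gamma\le1/2$. Let $\mA$ be a $p$-pass, $s$-bit algorithm for turnstile graph streams on $[N]$.

There is an algorithm that, given augmented query access to any graph $G$ with $m$ edges, makes
\[
O^*\left((m/r)^2\,(ps)^{2+c_1\gamma}\right)
\]
queries, and whose output is within total variation distance $1/20$ of the output of $\mA$ on a random stream. This stream is independent of the coins of $\mA$, its length is at most $N^{c_1/\gamma}$, and its graph is always a copy of $G^{+r}$.
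\end{theorem}

Take $r=m$. For a small constant $\gamma$, the streams have polynomial length and the bound is $O^*((ps)^{2+\delta})$. For $\gamma=1/\log N$, the streams have quasi-polynomial length and the bound is $O^*((ps)^2)$.

Call a graph problem \emph{insensitive} if its set of valid outputs does not change when vertices are renamed or when isolated vertices or edges are added. Examples include counting copies of any connected pattern with at least two edges, exactly or approximately, and estimating the arboricity. In property testing, the padding changes the proximity parameter by a factor of at most $2$ for properties such as bipartiteness, planarity and triangle-freeness.

Our query algorithm is \emph{coarse}: it samples neighbors uniformly and tolerates slightly inaccurate degrees (Definition~\ref{def:coarse}). Coarse algorithms can be run on turnstile streams, which gives an equivalence.

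\begin{corollary}[Equivalence of the models]\label{cor:equiv}
Consider an insensitive problem, where the number of edges is given to the algorithm, and fix $\delta>0$. Each of the following implications loses at most $1/20$ in success probability.
\begin{itemize}
\item Let $N/\log^2N\ge c_1m$. A $p$-pass, $s$-bit algorithm for graphs with $2m$ edges, correct on turnstile streams of length $N^{O(1/\delta)}$, yields a coarse algorithm with $O^*((ps)^{2+\delta})$ queries for graphs with $m$ edges.
\item A coarse algorithm with $Q$ queries yields a $Q$-pass, $O^*(Q^2)$-bit algorithm for turnstile streams of polynomial length.
\end{itemize}
\end{corollary}

In particular, polylogarithmic passes and space are equivalent to polylogarithmically many coarse queries. Theorem~\ref{thm:main} reproduces the output distribution on each graph separately, and padding changes neither the triangle count nor the arboricity. It therefore preserves the completeness and soundness of testable triangle counters in the sense of~\cite{ERV}.

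\paragraph{Optimality of the bound.}
The quadratic loss is real, even at arboricity $1$.

\begin{theorem}\label{thm:lb}
For every even $d\ge8$ there are forests $F_0,F_1$ with $d^2$ edges and equally many vertices, such that distinguishing them requires $\Omega(d)$ augmented queries. For every $r\le d^2$, a $3$-pass, $O^*(\sqrt d)$-bit turnstile algorithm distinguishes $F_0^{+r}$ from $F_1^{+r}$.
\end{theorem}

Theorem~\ref{thm:main} becomes false if the padding is omitted, or if $\mA$ need only handle streams whose final multiplicities are $0$ or $1$ (Remark~\ref{rem:needed}). In particular, we do not settle the space complexity of the insert-only problem studied in~\cite{ERV}. Our simulation bounds the number of queries, and not the computation between them.

\paragraph{Further results.}
When degrees are bounded, the loss in the exponent essentially disappears.

\begin{theorem}\label{thm:bounded}
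Suppose that $G$ has $n$ vertices and maximum degree at most $\Delta$, and set $m=\Delta n$. Then the conclusion of Theorem~\ref{thm:main} holds with $O^*\big(\Delta\,(m/r)\,(ps)^{1+c_1\gamma}\big)$ queries, all of them degree and neighbor queries.
\end{theorem}

As an example of a lower bound that transfers, we obtain the following.

\begin{corollary}\label{cor:matching}
Let $\eps>0$ be a small constant, let $\log^4n\le\Delta\le n^{\eps}$ and let $N=n^2$. Suppose a $p$-pass, $s$-bit algorithm for turnstile streams of polynomial length estimates the maximum matching size within $\pm\eps n$, in bipartite graphs with maximum degree at most $\Delta$ and at most $3n$ non-isolated vertices. Then $ps\ge\Delta^{\Omega(1/\eps)}$.
\end{corollary}

The form of this bound matches the $\Delta^{O(1/\eps)}$-query algorithm of Cohen and Roghani~\cite{CR}.

The two halves of the proof can also be stated in terms of \emph{OR queries}, which ask whether a given set of coordinates contains a nonzero one. Theorem~\ref{thm:A} shows that a turnstile algorithm for any problem about the support of a vector can be replaced by $O^*((ps)^{1+\delta})$ OR queries. Theorem~\ref{thm:B} shows that, for insensitive graph problems, $q$ OR queries can be replaced by $O^*(q^2)$ augmented queries. This covers the independent set and bipartite independent set oracles of~\cite{BHRRS}.

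\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Simulated model & General graphs & Constant degree\\
\hline
$p$ passes and $s$ bits, turnstile & $O^*((ps)^{2+\delta})$ & $O^*((ps)^{1+\delta})$\\
\hline
$q$ OR or independent set queries & $O^*(q^2)$ & $O^*(q)$\\
\hline
\end{tabular}
\caption{The number of augmented queries used by our simulations.}
\end{table}

\subsection{Overview of the simulation}

We pass through \emph{probe algorithms}. Such an algorithm may ask about any number of vertex pairs, and it pays only for the \emph{hits}, the pairs that turn out to be edges.

\textbf{From streams to probes.}
Suppose first that $\mA$ is a linear sketch of dimension $k$ over a large finite field. If the edges have random multiplicities, the sketch is a random vector in the span of the columns indexed by the edges. This span can be learned with $k$ hits, by repeatedly looking for an edge whose column lies outside the current span.

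For a general $\mA$, we split the stream among many players holding random vectors. The role of the sketch is then played by the Fourier characters that are biased for many players, given the messages so far. We look for an edge whose random multiplicity destroys one of these characters. A Riesz product argument shows that this can happen only $O(ps)$ times over all passes.

Over the integers, many edges that each destroy nothing could still have a large joint effect. We prevent this by making the multiplicities \emph{heavy-tailed}, so that a few edges dominate all the rest. The simulator finds these edges and runs $\mA$ as if there were no others.

\textbf{From probes to queries.}
We give the vertices of $G^{+r}$ random names, and reveal the names lazily. The isolated edges force an algorithm with few hits to probe only a small fraction of all pairs. To answer a probe, we must sample names conditioned on all earlier misses, and this conditional distribution depends on the whole graph. We maintain it as the uniform distribution over solutions of a sparse constraint system. Its marginals can be sampled by a local recursion that is subcritical whatever the degrees are. Only $O^*(q)$ vertices are ever named, and the square comes from pair queries involving them.

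\subsection{Additional related work}

\paragraph{Streams and linear sketches.}
Li, Nguyen and Woodruff~\cite{LNW} reduced turnstile algorithms to linear sketches. Ai, Hu, Li and Woodruff~\cite{AHLW} extended this to strict and multi-pass streams. Both reductions use extremely long streams, and Jiang, Liu and Yu~\cite{JLY} obtained one for streams of polynomial length. Kallaugher and Price~\cite{KP} showed that such reductions fail for restricted streams. The sketches produced by these results may depend on every coordinate, so they do not give query algorithms.

Splitting the input among many players and studying the large Fourier spectrum of their messages is an idea of Hosseini, Lovett and Yaroslavtsev~\cite{HLY}; see also~\cite{JLY}. Claim~\ref{clm:anchors} adapts the Riesz product proof of Chang's lemma~\cite{Chang}. Charging for only one of the two possible answers appears in the lifting theorems of Loff and Mukhopadhyay~\cite{LM}.

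\paragraph{Queries and streams.}
The second part of Corollary~\ref{cor:equiv} is a minor variant of the transformation of Fichtenberger and Peng~\cite{FP}. Constant-query testers have also been simulated in random-order streams~\cite{MMPS,CFPS}. The lower bounds of~\cite{FMW1,FMW2} concern specific problems, but unlike ours they hold for insert-only streams.

\paragraph{Local sampling.}
The recursion in Section~\ref{sec:local} follows the approach of Anand and Jerrum~\cite{AJ}, which He, Wang and Yin~\cite{HWY} applied to constraint satisfaction. Claim~\ref{clm:uniform} is a local uniformity statement in the style of~\cite{HSS}. The random-order scan in Section~\ref{sec:algB} is the device of Karp, Luby and Madras~\cite{KLM}.

\subsection{Organization}
Section~\ref{sec:prelim} defines the models. Section~\ref{sec:A} simulates streams by probes, and Section~\ref{sec:B} simulates probes by queries. These two sections are independent of each other. Section~\ref{sec:together} combines them, and Section~\ref{sec:lb} proves optimality.

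\section{Preliminaries}\label{sec:prelim}

\subsection{The streaming and query models}

A \emph{turnstile stream} over $[D]$ is a sequence of $\pm1$ updates to an initially zero vector in $\Z^D$, during which no coordinate becomes negative. Its \emph{support} is the set of coordinates that end up nonzero. In a graph stream, the coordinates are the pairs in $[N]$ and the support is the edge set. An $s$-bit algorithm keeps $s$ bits between updates. It may be non-uniform and has free access to a random string.

The \emph{augmented query model} allows degree queries, $i$th neighbor queries, pair queries, and uniform vertex and edge samples. As in~\cite{ERV}, the algorithm knows the number of edges. We write $d(v)$ for the degree of $v$ and $\Gamma(v)$ for its neighborhood.

\begin{definition}[Coarse algorithms]\label{def:coarse}
A $Q$-query algorithm is \emph{coarse} if it accesses adjacency lists only by drawing uniform neighbors, and its guarantee still holds when degree queries return arbitrary fixed values $\tilde d(v)\in(1\pm1/Q)d(v)$.
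\end{definition}

\begin{definition}[Probe algorithms]
A \emph{probe algorithm} accesses a set $S\subseteq[D]$ by adaptively asking whether $e\in S$, for any number of coordinates $e$. A coordinate for which the answer is positive is a \emph{hit}.
\end{definition}

An OR query is a sequence of probes that stops at its first hit. Conversely, the next hit of a probe algorithm can be found by binary search with $O(\log D)$ OR queries.

\subsection{Notations and useful inequalities}

Logarithms are to base $2$, and $\|x\|$ is the distance from $x$ to the nearest integer. For $\theta\in(\mathbb R/\Z)^D$, let $\chi_\theta(z)=\exp(2\pi i\,\theta\cdot z)$ and $\hat\mu(\theta)=\sum_z\mu(z)\chi_\theta(z)$. If $u$ is uniform in $\{0,\dots,w-1\}$, then summing a geometric series gives
\begin{equation}\label{eq:geom}
|\EX \exp(2\pi ixu)|\le 1/(2w\|x\|).
\end{equation}
Besides the usual Chernoff and Hoeffding bounds, we use the following.

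\begin{fact}\label{fact:chernoff}
Let $Y_1,Y_2,\ldots\in[0,1]$ satisfy $\sum_i\EX[Y_i\mid Y_1,\dots,Y_{i-1}]\le\mu$. Then $\Pr[\sum_iY_i\ge x]\le2^{-x}$ for all $x\ge6\mu$.
\end{fact}

\begin{fact}[see~\cite{NS}]\label{fact:poly}
Suppose a real polynomial $\varphi$ of degree at most $t$ maps $0,1,\dots,\ell$ into an interval of length $2$, where $\ell>t^2$. Then $|\varphi(1)-\varphi(0)|\le2t^2/(\ell-t^2)$.
\end{fact}

Indeed, Markov's inequality for polynomials shows that $x=\max_{[0,\ell]}|\varphi'|$ satisfies $x\le t^2(2+x)/\ell$.

\section{From Streams to Probes}\label{sec:A}

\begin{theorem}\label{thm:A}
Let $1/\log D\le\gamma\le1/2$ and $p,s\ge1$. For every $S\subseteq[D]$ there is a distribution $\mathcal D_S$ over turnstile streams with support $S$ and length $D^{O(1/\gamma)}$, such that the following holds. For every $p$-pass, $s$-bit algorithm $\mA$ there is a probe algorithm with at most $(ps)^{1+O(\gamma)}\log^{O(1)}D$ hits, whose output on every $S$ is within total variation distance $1/100$ of the output of $\mA$ on $\mathcal D_S$.
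\end{theorem}

\subsection{Preliminaries for the stream simulation}

Let $k=ps$. We assume $k\le D$, since otherwise we can probe everything. The simulator draws the random string of $\mA$ itself, so we treat $\mA$ as deterministic. With $c_0$ a large absolute constant, set
\begin{gather*}
\eta=\frac1{10^4p},\qquad h=\Big\lceil\frac{k+\log(1/\eta)}{\eta^2}\Big\rceil,\qquad b=2k+\lceil\log(10^4h)\rceil,\qquad t=b+\lceil\log(100/\eta)\rceil,\\
\ell=\lceil10t^2/\eta\rceil,\qquad J=1000k,\qquad \Lambda=J^4,\qquad L=c_0k\log D.
\end{gather*}
Let $j_0$ be the least integer with $36L\Lambda2^{-j_0/2}\le1/(7\ell ht)$. Then $2^{j_0}=(k\log D)^{O(1)}$. The following parameters affect only the length of the stream:
\begin{gather*}
W_{\max}=2\Lambda(2D)^{1/\gamma},\qquad \sigma=\lceil DW_{\max}\rceil,\qquad n_0=\lceil c_0(D\log(\sigma D)+t)\rceil,\\
n_1=hn_0,\qquad \sigma'=D(n_0+2\ell ht)\sigma .
\end{gather*}

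\paragraph{The multiplicities.}
Each $e\in[D]$ gets a \emph{scale} $W_e=2\Lambda\cdot2^{j_e}$. The $j_e$ are independent non-negative integers with $\Pr[j_e\ge j]=2^{-\gamma j}$. We condition on $\max_eW_e\le W_{\max}$, an event of probability at least $1/2$.

Define a random vector $X^S$ as follows. For $e\notin S$, let $X^S_e=0$. For $e\in S$, let $X^S_e$ be $1$ plus a sum of $ht$ independent uniform elements of $\{0,\dots,W_e-1\}$. Thus $1\le X^S_e\le htW_e$ on $S$.

\paragraph{The stream.}
There is a left side and a right side, each with $n_1$ \emph{narrow} players and $h$ \emph{wide} players. Player $i$ holds an independent vector $z_i$. It is uniform in $\{0,\dots,\sigma-1\}^D$ for a narrow player, and in $\{0,\dots,\sigma'-1\}^D$ for a wide one.

The left players insert their vectors one after another, and then the right players do so. Finally, a \emph{closer} adds $X^S-\sum_iz_i$, changing each coordinate monotonically. This defines $\mathcal D_S$. The stream has support $S$ and length $D^{O(1/\gamma)}$, and no coordinate becomes negative.

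\paragraph{Transcripts.}
The \emph{message} of a participant in a pass is the state of $\mA$ after its part of the stream. Each pass has two \emph{phases}. In the first, the left side speaks and the right side is \emph{silent}. In the second, the right side and the closer speak and the left side is silent.

Let $\tau$ be the transcript of some number of phases. It occurs if and only if each $z_i$ lies in a set $A_i(\tau)$ and the closer's vector lies in a set $A_0(\tau)$. Each set is determined by the messages that its owner has received and sent. Let $\mu_i$ be the uniform distribution on $A_i(\tau)$. Let $R(\tau)$ be the product over the players of the density of $A_i(\tau)$ in its box. For fixed scales, the probability of $\tau$ is
\begin{equation}\label{eq:F}
F_\tau(S)=R(\tau)\cdot\Pr_{z_i\sim\mu_i}\Big[X^S-\sum_iz_i\in A_0(\tau)\Big]\le R(\tau).
\end{equation}
Note that $R(\tau)$ depends on neither $S$ nor the scales. The vectors $z_i$ and the closer's at most $p$ messages determine all other messages. Hence, for any fixed number of phases,
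\begin{equation}\label{eq:R}
\sum_\tau R(\tau)\le2^k .
\end{equation}

\begin{definition}[Surviving characters]
At the start of a phase, let $a(\theta)$ be the average of $|\hat\mu_i(\theta)|$ over the narrow players of the silent side. For a set $K\subseteq S$ of \emph{anchors}, let
\[
\Theta=\{\theta:\ a(\theta)\ge1/2\text{ and }W_e\|\theta_e\|\le1\text{ for all }e\in K\},\qquad
\kappa_e=\max_{\theta\in\Theta}\|\theta_e\| .
\]
\end{definition}
The set $\Theta$ is compact and contains $0$, so the maximum exists.

\subsection{The algorithm}

\alg{\textsf{Simulate-Stream}
\begin{enumerate}
\item Draw the scales. Let $K=\emptyset$ and let $\tau$ be empty.
\item For each of the $2p$ phases:
\begin{enumerate}
\item Probe the coordinates with $W_e\kappa_e\ge\Lambda$ in a fixed order. At the first $e\in S$, add $e$ to $K$, recompute $\kappa$, and restart this step.
\item Probe all coordinates with $W_e\kappa_e\ge\Lambda2^{-j_0}$. Let $B$ be the set of all hits so far.
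\item Extend $\tau$ by one phase to $\tau'$, chosen with probability $F_{\tau'}(B)/F_\tau(B)$.
\end{enumerate}
\item Return the output determined by $\tau$.
\end{enumerate}
Abort if $|K|$ reaches $J$, if $F_\tau(B)=0$, or at hit number $\lceil J+6L2^{\gamma j_0}\rceil$.}

The last rule enforces the bound on the hits in Theorem~\ref{thm:A}. For fixed $S$ and scales, Steps~2(a) and~2(b) are determined by the transcript. In the analysis we carry out these steps along the \emph{true} transcript of $\mA$ on $\mathcal D_S$, stopping only if $|K|$ reaches $J$.

\subsection{Bounding the number of hits}

\begin{claim}\label{clm:anchors}
Along the true transcript, $|K|$ reaches $J$ with probability at most $10^{-3}$.
\end{claim}
\begin{proof}
Fix the scales, and let $e_1,e_2,\dots$ be the anchors in order. When $e_l$ is added, pick by a fixed rule a witness $\theta^l\in\Theta$ such that
\begin{equation}\label{eq:triangular}
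W_{e_l}\|\theta^l_{e_l}\|\ge\Lambda,\qquad W_{e_j}\|\theta^l_{e_j}\|\le1\quad\text{for }j<l.
\end{equation}
For each narrow player $i$ that is silent at that time, choose a unit complex number $\omega_{l,i}$ with $\omega_{l,i}\hat\mu_i(\theta^l)=|\hat\mu_i(\theta^l)|$. For the other narrow players let $\omega_{l,i}=0$. Put
\[
y_{l,i}(z)=\mathrm{Re}\,\big(\omega_{l,i}\chi_{\theta^l}(z)\big),\qquad Y_l=\sum_iy_{l,i}(z_i).
\]

\emph{Each $Y_l$ is large.} Let $\tau$ be the transcript at the start of the phase in which $e_l$ is added. Under $\prod_i\mu_i$, the mean of $Y_l$ is $n_1a(\theta^l)\ge n_1/2$. By Hoeffding's inequality, the probability that $\tau$ occurs and $Y_l<n_1/4$ is at most $R(\tau)\exp(-n_1/32)$. By~\eqref{eq:R}, all the $Y_l$ are at least $n_1/4$, except with probability $2pJ2^k\exp(-n_1/32)<10^{-4}$.

\emph{The sum of $J$ of them is not large.} Fix a full transcript that produces $J$ anchors. It determines the functions $y_{l,i}$. For a narrow player $i$, let $\Pi(z)=\prod_{l\le J}(1+y_{l,i}(z)/16)$. We first show that $\EX\,\Pi(z_i)\le\exp(3)$ when $z_i$ is uniform in its box.

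Let $v$ be a random vector supported on the anchors, whose entries $v_{e_l}$ are independent and uniform in $\{0,\dots,W_{e_l}/J^2-1\}$. Fix $z$. In the $l$th factor of $\Pi(z+v)$, replace $v_{e_1},\dots,v_{e_{l-1}}$ by $0$. By~\eqref{eq:triangular}, this moves the character by at most $2\pi/J$. So the original factor is at most $1+1/J$ times the new one.

Now average the new factors over $v_{e_1}$, then over $v_{e_2}$, and so on. At step $l$, only the $l$th factor depends on $v_{e_l}$. By~\eqref{eq:geom} and~\eqref{eq:triangular}, its average is at most $1+1/J^2$. Hence $\EX_v\Pi(z+v)\le\exp(2)$.

Let $z$ be uniform in the box extended downwards by $\lfloor W_{\max}\rfloor$ in every coordinate. Then $z+v$ takes each value in the original box with probability at least $\sigma^{-D}(1+1/D)^{-D}$. Since $\Pi\ge0$, the bound $\exp(3)$ follows.

Since $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$, the product of $\Pi(z_i)$ over all $2n_1$ narrow players is at least $\exp(\sum_lY_l/16-Jn_1/256)$. Markov's inequality gives
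\[
\Pr\Big[\sum_{l\le J}Y_l\ge Jn_1/4\Big]\le\exp(6n_1-Jn_1/100)=\exp(6n_1-10kn_1).
\]
There are at most $2^{k(2n_1+2h+1)}\le2^{5kn_1}$ transcripts. The union of these events thus has probability at most $\exp(-n_1/2)<10^{-4}$, and the claim follows.
\end{proof}

The next claim is the reason for the heavy tails.

\begin{claim}\label{clm:tail}
With probability at least $1-2\cdot10^{-3}$ over the scales and the stream, there are fewer than $J$ anchors and fewer than $J+6L2^{\gamma j_0}$ hits, and after Step~2(b) of every phase
\begin{equation}\label{eq:closed}
\sum_{e\in S\setminus B}W_e\kappa_e\le\frac1{7\ell ht}.
\end{equation}
\end{claim}
\begin{proof}
By Claim~\ref{clm:anchors} we may assume that the final set $K$ has size less than $J$. Let $\kappa_e^*$ be the maximum over the phases of the value of $\kappa_e$ after Step~2(a). Let $M_j$ be the number of $e\in S\setminus K$ with $W_e\kappa^*_e\ge\Lambda2^{-j}$. Step~2(a) ensures that $M_0=0$. We show that, except with probability $10^{-3}$,
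\begin{equation}\label{eq:Mj}
M_j\le6L2^{\gamma j}\qquad\text{for all }j\ge0 .
\end{equation}

Fix a full transcript $\tau$ and a list of fewer than $J$ anchors, together with their scales and the phases in which they are added. There are $D^{O(J)}$ such lists, and $\tau$ and the list determine $\kappa^*$. Let the remaining scales be independent and unconditioned, and put $\lambda=\sum_{e\in S\setminus K}(2\kappa_e^*)^\gamma$.

We have $\Pr[2^{j_e}\ge x]\le x^{-\gamma}$ for $x>0$, and $\Pr[2^{j_e}\ge x]\ge x^{-\gamma}/2$ for $x\ge1$. Therefore $\EX M_j\le\lambda2^{\gamma j}$ and $\Pr[M_0=0]\le\exp(-\lambda/2)$. If $\lambda>L$, then $M_0=0$ has probability at most $\exp(-L/2)$. If $\lambda\le L$, then by Fact~\ref{fact:chernoff} and $L\gamma\ge1$, condition~\eqref{eq:Mj} fails with probability at most $\sum_j2^{-6L2^{\gamma j}}\le2\cdot2^{-6L}$.

In both cases, the probability that $M_0=0$ and~\eqref{eq:Mj} fails is at most $\exp(-L/2)$. Conditioning the scales costs a factor of $2$. Given the scales, $\tau$ has probability at most $R(\tau)$. So by~\eqref{eq:R} the total failure probability is at most $2\cdot2^kD^{O(J)}\exp(-L/2)\le10^{-3}$.

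Every hit is an anchor or is counted by $M_{j_0}$, which bounds the hits. Using $\gamma\le1/2$ and $J\le L$, the sum in~\eqref{eq:closed} is at most
\[
\sum_{e\in S}\min\{W_e\kappa_e^*,\Lambda2^{-j_0}\}\le(J+M_{j_0})\Lambda2^{-j_0}+\sum_{j>j_0}M_j\Lambda2^{1-j}\le36L\Lambda2^{-j_0/2}.\qedhere
\]
\end{proof}

\subsection{Correctness of Simulate-Stream}

Call a transcript $\tau$ at the start of a phase \emph{good} if the following hold: the limits on anchors and hits are not reached by the end of Step~2(b), inequality~\eqref{eq:closed} holds, and $A_i(\tau)$ has density at least $2^{-b}$ for every wide player $i$.

A wide player has at most $2^{2k+1}$ possible sets over the whole execution. Its vector lies in one of density below $2^{-b}$ with probability at most $2^{2k+1-b}$. A union bound over the $2h$ wide players and Claim~\ref{clm:tail} show that all prefixes of the true transcript are good with probability at least $1-3\cdot10^{-3}$.

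Fix a good $\tau$. We split the narrow players of the silent side into $h$ groups of size $n_0$, so that the average of $|\hat\mu_i(\theta)|$ in every group is at most $a(\theta)+0.1$ for every $\theta$. Such a partition exists. Indeed, each $|\hat\mu_i|$ is $2\pi\sigma D$-Lipschitz in the maximum norm, so it suffices to have error $0.05$ on a grid of $(400\sigma D)^D$ points. By Hoeffding's inequality, a random partition fails with probability at most $h(400\sigma D)^D\exp(-n_0/200)<1$.

Give each group one wide player of the silent side, and $t$ of the $ht$ summands of each anchor's multiplicity. Let $Z_g$ be the vector formed by the summands of group $g$, minus the vectors $z_i\sim\mu_i$ of its players. The $Z_g$ are independent.

\begin{claim}\label{clm:shift}
Let $y\in\Z^D$ be supported on $S\setminus B$, with $0\le y_e\le htW_e$. Then $Z_g$ and $Z_g+y$ are within total variation distance $\eta$.
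\end{claim}
\begin{proof}
Let $f:\Z^D\to[0,1]$ and $\psi(j)=\EX f(Z_g+jy)$. We must bound $|\psi(1)-\psi(0)|$. For $0\le j\le\ell$, all values of $Z_g+jy$ lie in one box of side $\sigma'(1+1/D)$, so we may assume that $f$ vanishes outside it.

Write the law of $Z_g$ as $\nu*\xi$, where $\nu$ is the contribution of the wide player. Then
\[
\psi(j)=\int\overline{\hat f(\theta)}\,\hat\nu(\theta)\,\hat\xi(\theta)\,\chi_\theta(y)^j\,d\theta,\qquad
\int|\hat f\hat\nu|\le\|f\|_2\|\nu\|_2\le2\cdot2^{b/2},
\]
by Parseval's identity and the density of the wide player's set.

If $\theta\notin\Theta$ then $|\hat\xi(\theta)|\le2^{-t}$. To see this, suppose first that $a(\theta)<1/2$. Then the AM--GM inequality gives $|\hat\xi(\theta)|\le0.6^{n_0}$. Otherwise some anchor has $W_e\|\theta_e\|>1$, and we apply~\eqref{eq:geom} to its $t$ summands.

If $\theta\in\Theta$ then $\|\theta\cdot y\|\le1/(7\ell)$ by~\eqref{eq:closed}. So on $[0,\ell]$ the function $j\mapsto\chi_\theta(y)^j$ is within $1/t!\le2^{-t}$ of its Taylor polynomial of degree $t-1$.

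Hence on $\{0,\dots,\ell\}$ the function $\psi$ is within $2^{1+b/2-t}\le\eta/50$ of a real polynomial of degree less than $t$. Fact~\ref{fact:poly} gives $|\psi(1)-\psi(0)|\le2\eta/9+\eta/25\le\eta$.
\end{proof}

An additive error of $\eta$ is not enough, because the probability in~\eqref{eq:F} may be as small as $2^{-k}$. Having many groups makes the error multiplicative.

\begin{claim}\label{clm:mult}
For every extension $\tau'$ of $\tau$ by one phase,
\[
|F_{\tau'}(S)-F_{\tau'}(B)|\le4\eta F_{\tau'}(S)+2\eta2^{-k}R(\tau').
\]
\end{claim}
\begin{proof}
The sets of the silent players are the same for $\tau$ and $\tau'$. Write $X^S=X^B+y$ and condition on $y$. Let $Z=\sum_gZ_g$. Since $K\subseteq B$, equation~\eqref{eq:F} gives a function $f:\Z^D\to[0,1]$ for which the two probabilities are $R(\tau')\EX f(Z+y)$ and $R(\tau')\EX f(Z)$.

Let $\rho_g$ be the law of $Z_g$, and let $\delta_g=\max\{0,1-\rho_g(Z_g-y)/\rho_g(Z_g)\}$. Absorbing the shift $y$ into $Z_g$ shows that
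\[
\EX f(Z+y)\ge\EX[f(Z)(1-\delta_g)]\qquad\text{for every }g.
\]
The $\delta_g$ are independent and lie in $[0,1]$, and $\EX\delta_g\le\eta$ by Claim~\ref{clm:shift}. So their average exceeds $2\eta$ with probability at most $\exp(-2\eta^2h)\le\eta2^{-k}$. Averaging the last display over $g$ gives
\[
\EX f(Z+y)\ge(1-2\eta)\EX f(Z)-\eta2^{-k}.
\]
The same argument with $f(\cdot+y)$ and $-y$ gives this inequality with the two expectations exchanged. The claim follows by combining the two and averaging over $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Couple the true and simulated transcripts phase by phase, using the same scales. Suppose they agree on a good $\tau$. The two laws of the next phase are the normalizations of $(F_{\tau'}(S))_{\tau'}$ and $(F_{\tau'}(B))_{\tau'}$. Their total variation distance is at most $\sum_{\tau'}|F_{\tau'}(S)-F_{\tau'}(B)|/F_\tau(S)$. This expression equals $1$ when $F_\tau(B)=0$, so it also covers that case of aborting.

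By Claim~\ref{clm:mult} and~\eqref{eq:R}, each phase contributes at most $6\eta$ to the probability of disagreement. The total is at most $3\cdot10^{-3}+12p\eta<1/100$.
\end{proof}

\section{From Probes to Queries}\label{sec:B}

\begin{theorem}\label{thm:B}
Let $1\le r\le m$ and $N/\log^2N\ge c_1m$. Let $\mB$ be a probe algorithm on the pairs in $[N]$ with at most $q\ge1$ hits, and let $\bar q=qm/r$. There is a coarse algorithm with $O^*(\bar q^{\,2})$ queries such that, for every $G$ with $m$ edges, its output is within total variation distance $1/100$ of the output of $\mB$ on a uniformly random copy of $G^{+r}$ in $[N]$.

If instead $G$ has $n$ vertices and maximum degree at most $\Delta$, and $m=\Delta n$, then $O^*(\Delta\bar q)$ degree and neighbor queries suffice.
\end{theorem}

\subsection{Preliminaries for the probe simulation}

We fix the coins of $\mB$ and assume that it never repeats a probe. Let $H$ be $G^{+r}$ without its isolated vertices. It has at most $4m$ vertices, its degrees are at most $m$, and their sum is at most $4m$. We count queries to $H$, each of which needs $O(1)$ queries to $G$. A \emph{dart} is a sample that equals each directed edge of $H$ with probability exactly $1/(4m)$, and fails otherwise. It can be drawn with one edge sample from $G$.

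The random copy of $H$ is given by a uniform injection $x:V(H)\to[N]$. We call $x_v$ the \emph{label} of $v$. Set
\[
C=\lceil20\log N\rceil,\qquad\zeta=\frac1{100C^2},\qquad\beta=\frac{40q\log N}r .
\]
For $c_1$ large, $N$ is large and $m\le\zeta N/8$. Note that $\beta m=O^*(\bar q)$. The \emph{level} $\lev(v)$ is a power of two in $[d(v),4d(v)]$, computed by a fixed rule from the reported degree. For a set $P$ of label pairs, let $P(c)=\{c':\{c,c'\}\in P\}$.

\begin{claim}\label{clm:budget}
With probability at least $1-1/N$, the algorithm $\mB$ probes at most $\beta N^2$ pairs.
\end{claim}
\begin{proof}
The final set $P$ of probed pairs is determined by the list of hits, so it has at most $N^{2q}$ possible values. Fix one with $|P|>\beta N^2$. It can occur only if it contains at most $q$ of the $r$ added edges.

Expose the labels of these edges one edge at a time, and delete from $P$ the pairs that contain an exposed label. Each step deletes at most $2N$ pairs, and at most $8|P|/N$ in conditional expectation. By Fact~\ref{fact:chernoff}, half of $P$ gets deleted with probability at most $2^{-|P|/(4N)}\le N^{-10q}$. Until that happens, each edge lands in $P$ with conditional probability at least $\beta$. Finally, $\Pr[\mathrm{Bin}(r,\beta)\le q]\le\exp(-\beta r/8)\le N^{-7q}$. A union bound finishes the proof.
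\end{proof}

\begin{definition}[Instances]
An \emph{instance} consists of a set $U\subseteq V(H)$, a list $A_v\subseteq[N]$ for each $v\in U$, and a set $P$ of label pairs. A \emph{solution} is an injection $x:U\to[N]$ with $x_v\in A_v$ that maps no edge of $H[U]$ into $P$. The instance is \emph{light} if $d(v)|P(c)|\le\zeta N$ for all $v\in U$ and $c\in A_v$.
\end{definition}

Probabilities in an instance refer to a uniform solution. Consider the instance with $v$ deleted from $U$. Let $\pi(v,c)$ be the probability in it that no vertex has label $c$ and no neighbor of $v$ has a label in $P(c)$. Let $\bar\pi(v)=\frac1N\sum_{c\in A_v}\pi(v,c)$. Counting solutions gives
\begin{equation}\label{eq:marginal}
N\cdot\Pr[x_v=c]=\pi(v,c)/\bar\pi(v)\qquad\text{for }c\in A_v .
\end{equation}

\begin{claim}\label{clm:uniform}
A light instance whose lists have size at least $0.6N$ has a solution. Moreover, $\bar\pi(v)\ge1/2$ and $\frac1{2N}\le\Pr[x_v=c]\le\frac2N$ for all $v\in U$ and $c\in A_v$.
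\end{claim}
\begin{proof}
We use induction on $|U|$, the empty case being trivial. Apply the claim to the instance without $v$. A union bound gives
$1-\pi(v,c)\le\frac2N\big(4m+d(v)|P(c)|\big)\le4\zeta$ for $c\in A_v$. Hence a solution exists and $1/2\le\bar\pi(v)\le1$. Now use~\eqref{eq:marginal}.
\end{proof}

\subsection{Sampling labels locally}\label{sec:local}

Our instances are stored as follows. We keep the set $T=V(H)\setminus U$, a set $S_u$ of labels for each $u\in T$, a set of \emph{used} labels, and a set of \emph{banned} pairs (label, level). The list $A_v$ consists of the unused labels $c$ such that $(c,\lev(v))$ is not banned and $c\notin S_u$ for all $u\in T\cap\Gamma(v)$. So $A_v$ can be computed with $|T|+1$ queries.

To \emph{propose} from a vertex set $Y$ means to output at most one vertex, where each $v\in Y$ is output with probability exactly $C/N$. We need three kinds of sets.
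\begin{itemize}
\item For $Y=\Gamma(u)$: with probability $Cd(u)/N$, draw a uniform neighbor of $u$.
\item For $Y=V(H)$: with probability $4Cm/N$, draw a dart, and keep its tail $v$ with probability $1/d(v)$.
\item For the set $Y=V_\ell$ of vertices of level $\ell$: with probability $16Cm/(\ell N)$, draw a dart. If its tail $v$ has level $\ell$, keep it with probability $\ell/(4d(v))$.
\end{itemize}

\alg{
$\Test(Y,c)$: Propose $v$ from $Y$. Return $v$ if $\Coin(v,c)=1$. Otherwise, return nothing.

\medskip
$\Coin(v,c)$:
\begin{enumerate}
\item Return $0$ if $v\notin U$, if $c\notin A_v$, or if this call is nested within $C$ other calls to \Coin.
\item Pick $j$ uniformly from $\{0,\dots,C-1\}$ and run $j$ trials. A trial picks a uniform $c'\in[N]$, and succeeds if $c'\in A_v$ and $\Free(v,c')=1$.
\item Return $1$ if all the trials fail and $\Free(v,c)=1$. Otherwise, return $0$.
\end{enumerate}
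$\Free(v,c)$, working on a temporary copy of the instance:
\begin{enumerate}
\item Move $v$ to $T$ with $S_v=\emptyset$.
\item If $\Test(V(H),c)$ returns a vertex, return $0$. Otherwise, mark $c$ as used.
\item For each $c'\in P(c)$: if $\Test(\Gamma(v),c')$ returns a vertex, return $0$; otherwise add $c'$ to $S_v$.
\item Return $1$.
\end{enumerate}}

\begin{claim}\label{clm:coin}
In a light instance, a call to \Coin{} leads to $O(1)$ calls to \Coin{} and $O(|T|+C)$ queries in expectation. If all lists have size at least $0.7N$, then $\Coin(v,c)$ returns $1$ with probability $\frac NC\Pr[x_v=c]\pm N^{-19}$.
\end{claim}
\begin{proof}
Lists only shrink in the recursion, so all instances are light. A call to \Free{} draws at most $\frac CN(4m+d(v)|P(c)|)\le2C\zeta$ samples in expectation. A call to \Coin{} invokes \Free{} at most $C$ times. It therefore has at most $2C^2\zeta=1/50$ direct recursive calls in expectation, which gives the first statement.

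Each level of the recursion removes at most $\zeta N+1$ labels from a list. So Claim~\ref{clm:uniform} applies to all instances that arise.

Suppose first that the recursive coins have exactly the probabilities $\frac NC\Pr[x_w=c']$. Then $\Test(Y,c')$ returns each $w\in Y\cap U$ with probability $\Pr[x_w=c']$. These events are disjoint because $x$ is injective, so \Test{} has the law of the vertex of $Y\cap U$ that carries $c'$, if any. Each update in \Free{} is exactly the conditioning on the failure of the preceding test. Hence $\Free(v,c)$ returns $1$ with probability $\pi(v,c)$, and $\Coin(v,c)$ returns $1$ with probability
\[
\pi(v,c)\cdot\frac1C\sum_{j<C}(1-\bar\pi(v))^j=\frac{\pi(v,c)}{C\bar\pi(v)}\Big(1-(1-\bar\pi(v))^C\Big).
\]
By~\eqref{eq:marginal}, this is within $2^{-C}$ of the target.

Now let $\eps_j$ be the largest error of a coin that has $j$ levels of recursion left. Coupling its recursive calls with exact coins gives $\eps_j\le\eps_{j-1}/50+2^{-C}$. Since $\eps_0\le1$, we get $\eps_C\le N^{-19}$.
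\end{proof}

We use two more operations. Both have total variation error $O(N^{-18})$ when the lists have size at least $0.75N$.
\begin{itemize}
\item To \emph{draw} $x_v$, pick uniform labels $c$ until $\Coin(v,c)=1$. This takes $O(C)$ attempts in expectation.
\item The \emph{edge test} for $\{a,b\}$ finds the edge of $H[U]$ with these labels, if any. With probability $4C^2m/N^2$ it draws a dart $(u,v)$. It accepts if $\Coin(u,a)=1$ and then $\Coin(v,b)=1$. The second coin is flipped in the instance where $u\in T$, $S_u=P(a)$ and $a$ is used. With exact coins, $(u,v)$ is accepted with probability $\Pr[x_u=a,\,x_v=b]$.
\end{itemize}

\subsection{The algorithm}\label{sec:algB}

The simulator keeps a set $T$ of labeled vertices, the set $P$ of probed pairs, and the banned pairs. These define the \emph{current instance}, in which the used labels are those of $T$, and $S_u=P(x_u)$. Banning keeps this instance light. To keep the lists large, the procedure \Scout{} labels a vertex with probability $C/N$ whenever a neighbor removes a label from its list.

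\Scout{} marks pairs $(u,c)$ as \emph{processed}. A pair $(v,c)$ is \emph{fresh} if $v\notin T$, $c$ is unused, $(c,\lev(v))$ is not banned, and no processed pair $(u',c)$ has $u'\in\Gamma(v)$. We check these conditions in this order. For the last one, we make pair queries to the relevant vertices $u'$ in random order, and stop at the first neighbor.

\alg{\textsf{Simulate-Probes}
\begin{enumerate}
\item Draw $\lceil640C\beta m/\zeta\rceil$ darts. Put their tails in $T$, with distinct uniform labels.
\item For each probe $\{a,b\}$ of $\mB$:
\begin{enumerate}
\item For each $c\in\{a,b\}$ and each level $\ell\le4m$ such that $(c,\ell)$ is not banned and $\ell(|P(c)|+1)>\zeta N$, do the following. Run $\Test(V_\ell,c)$, and add the returned vertex, if any, to $T$ with label $c$. Ban $(c,\ell)$ and call \Scout.
\item Answer the probe as follows.
\begin{itemize}
\item If $a$ and $b$ are both used, make a pair query.
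\item If exactly one is used, say $a=x_u$, run $\Test(\Gamma(u),b)$. Flip its coin only if the proposed pair $(v,b)$ is fresh.
\item If neither is used, run the edge test.
\end{itemize}
Add any vertices found to $T$ with their labels. Add $\{a,b\}$ to $P$ and call \Scout.
\end{enumerate}
\item Return the output of $\mB$.
\end{enumerate}
\Scout: While some pair $(u,c)$ with $u\in T$ and $c\in P(x_u)$ is unprocessed:
\begin{enumerate}
\item If $c$ is unused, propose $v$ from $\Gamma(u)$. If $(v,c)$ is fresh, draw $x_v$ and add $v$ to $T$.
\item Mark $(u,c)$ as processed.
\end{enumerate}}

At the start of Step~2(b) all pairs are processed. So there $(v,b)$ is fresh exactly when $v\in U$ and $b\in A_v$, and the check does not change the law of the test.

Step~2(a) keeps the current instance light. It also ensures that
\begin{equation}\label{eq:join}
d(u)\,|P(x_u)|\le\zeta N\quad\text{when $u$ joins $T$,}
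\end{equation}
where $P$ includes the current probe if $u$ joins in Step~2(b).

If $(c,\ell)$ is banned then $|P(c)|>\zeta N/(2\ell)$, because $\ell\le\zeta N/2$. So while $|P|\le\beta N^2$,
\begin{equation}\label{eq:banned}
\text{at most $4\beta\ell N/\zeta$ labels are banned at level $\ell$.}
\end{equation}

\subsection{Correctness of Simulate-Probes}

In the \emph{ideal run}, a uniform injection $x$ is chosen in advance. The labels in Step~1 and the results of all tests and draws are read from $x$. The darts of Step~1 and the proposals of \Scout{} are drawn as in the algorithm.

In this run $\mB$ receives the true answers for the copy $x(H)$. At each point, the conditional law of $x$ on $U$ is uniform over the solutions of the current instance. Indeed, each step reveals the label of a vertex, or reveals that a label or a pair of labels is absent from a specified place, and the instance records exactly this information.

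An \emph{offer} to $v$ is a triple $(u,v,c)$ such that $v\in\Gamma(u)$ and $(v,c)$ is fresh when \Scout{} takes up $(u,c)$. Each offer puts $v$ in $T$ with probability $C/N$.

\begin{claim}\label{clm:roomy}
With probability $1-O(1/N)$, throughout the ideal run $|P|\le\beta N^2$ and all lists have size at least $0.75N$.
\end{claim}
\begin{proof}
The first part is Claim~\ref{clm:budget}. Each of the following also holds with probability $1-O(1/N)$.
\begin{enumerate}
\item[(i)] Step~1 finds every vertex of level above $\zeta/(40\beta)$. Indeed, a dart has such a vertex as its tail with probability at least $\zeta/(640\beta m)$.
\item[(ii)] No vertex stays outside $T$ after $N/10$ offers. For a given vertex this has probability at most $\exp(-C/10)\le N^{-2}$.
\item[(iii)] At most $C$ vertices join $T$ during any call to \Scout. A call starts with the pairs of at most two new vertices, and at most one other pair whose label is unused. By~\eqref{eq:join}, these pairs and those of the first $C$ vertices to join produce at most $(C+3)C\zeta\le1$ proposals in expectation. By Fact~\ref{fact:chernoff}, they produce $C$ or more with probability at most $2^{-C}$. There are at most $N^3$ calls.
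\end{enumerate}
Now let $v\notin T$. At most $\zeta N$ labels are used. At most $N/10$ are banned at the level of $v$, by~(i) and~\eqref{eq:banned}. Any other label that is excluded by a processed pair gave an offer to $v$, so by~(ii) there are at most $N/10$ of these. Unprocessed pairs exclude at most $(C+3)\zeta N$ more, by~(iii) and~\eqref{eq:join}. The total is below $N/4$.
\end{proof}

There are at most $N^3$ top-level tests and draws. By Claims~\ref{clm:coin} and~\ref{clm:roomy}, the algorithm can be coupled with the ideal run so that their states agree throughout, with probability $1-O(1/N)$.

\subsection{Query complexity}

We stop the ideal run if the conclusion of Claim~\ref{clm:roomy} fails. We then sum, along this run, the expected cost of each step given the current state. This bounds the expected cost of the algorithm for as long as the coupling holds.

Let $N\Xi$ be the number of offers. Let $N\Xi_0$ be the number of fresh pairs $(v,b)$ with $v\in\Gamma(u)$, summed over all calls $\Test(\Gamma(u),b)$ in Step~2(b).

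\begin{claim}\label{clm:size}
The expectations of $\Xi_0$, of $\Xi$, of $|T|$, and of the numbers of darts and calls to \Coin{} are all $O^*(\bar q)$.
\end{claim}
\begin{proof}
By Claim~\ref{clm:uniform}, each pair counted in $\Xi_0$ contributes at least $1/(2N)$ to the conditional probability that its probe is a hit. There are at most $q$ hits, so $\EX\Xi_0\le2q$.

A pair $(u,c)$ with $c$ unused arises either from such a test or when $u$ joins $T$. By~\eqref{eq:join}, $\Xi\le\Xi_0+\zeta|T|$.

By~\eqref{eq:banned}, the tests of Step~2(a) at any one level draw at most $64C\beta m/\zeta$ darts in expectation. The edge tests draw at most $4C^2\beta m$. Counting the vertices added by Step~1, Step~2(a), hits and offers, we get
\[
\EX|T|\le O^*(\bar q)+2q+C\,\EX\Xi\le O^*(\bar q)+C\zeta\,\EX|T| .
\]
As $C\zeta<1/2$, this bounds $\EX|T|$ and then $\EX\Xi$. The top-level coins come from the darts above, from $C\Xi_0$ expected fresh proposals in Step~2(b), and from at most $|T|$ draws. Claim~\ref{clm:coin} bounds the recursive calls and their darts.
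\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Markov's inequality, there is $M=O^*(\bar q)$ such that $|T|\le M$ with probability at least $1-10^{-3}$. Stop the run also when $|T|>M$. By Claims~\ref{clm:coin} and~\ref{clm:size}, the coins cost $O^*(\bar qM)$ queries in expectation. Probes between used labels cost at most $M^2$.

It remains to count the top-level proposals from neighborhoods and their freshness checks. Each pair $(u,c)$ causes at most two proposals, one in Step~2(b) and one in \Scout. There are three cases for a proposed $v$.
\begin{itemize}
\item If $v\in T$, the cost is $O(1)$. The expected number of such proposals is at most $M^2\cdot N\cdot2C/N$.
\item If $(c,\lev(v))$ is banned, the cost is $O(1)$. By~\eqref{eq:banned}, the expected number for one $u$ is at most $\frac{2C}N\sum_v4\beta\,\lev(v)N/\zeta=O^*(\bar q)$.
\item Otherwise, let $i$ be the number of processed pairs $(u',c)$ with $u'\in\Gamma(v)$. The random scan costs $O(M/(i+1))$ in expectation. For $i=0$ the pair is fresh, and there are $C\,\EX[\Xi_0+\Xi]$ such proposals in expectation.

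For $i\ge1$, the pair $(v,c)$ was fresh when the first of those pairs was taken up, so it belongs to an offer. It has at most two chances to be proposed for each value of $i$. The expected cost is therefore $\EX[N\Xi]\cdot\frac{2C}N\sum_{i\le M}O(M/(i+1))=O^*(\bar qM)$.
\end{itemize}
The expected total is $O^*(\bar q^{\,2})$. We abort after $10^3$ times this many queries.

Suppose now that degrees are reported within a factor $1\pm\xi$. The levels are still valid, and each probability used in a proposal changes by a factor $1\pm O(\xi)$. So the run can be coupled with one that has the same levels and exact probabilities, except with probability $O(\xi)$ times the expected number of samples. This is at most $10^{-3}$ for a suitable $\xi=1/O^*(\bar q^{\,2})$. Hence the algorithm is coarse, and all errors sum to less than $1/100$.

For bounded degree, draw the darts of $G$ by choosing a uniform pair in $[n]\times[\Delta]$ and making a neighbor query. Whenever a vertex joins $T$ or is passed to \Coin, read and store its neighbors and their degrees. All pair queries and neighbor proposals are then answered from storage. By Claim~\ref{clm:size}, this takes $O^*(\Delta\bar q)$ queries.
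\end{proof}

\section{The Equivalence and Its Consequences}\label{sec:together}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:bounded}]
Apply Theorem~\ref{thm:A} with $D=\binom N2$, and apply Theorem~\ref{thm:B} to the resulting probe algorithm. The stream is drawn from $\mathcal D_S$, where $S$ is the edge set of a uniformly random copy of $G^{+r}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
The first item is Theorem~\ref{thm:main} with $r=m$ and a small constant $\gamma=\Theta(\delta)$.

For the second, we follow~\cite{FP}: answer one query per pass and store all the answers. A pair query needs one counter. An edge or neighbor sample needs one $\ell_0$-sampler, which takes $O^*(1)$ bits~\cite{JST}. A degree is the support size of a subvector, and can be estimated within $1\pm1/Q$ using $O^*(Q^2)$ bits~\cite{KNW}. Repeated degree queries reuse the stored estimate. Each primitive is run with error probability $1/(20Q)$.
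\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matching}]
Behnezhad, Roghani and Rubinstein~\cite{BRR} proved the following for small $\eps$ and $\log^4n\le\Delta\le n^\eps$. Estimating the maximum matching size of an $n$-vertex bipartite graph of maximum degree $\Delta$ within additive error $\eps n$, with probability at least $0.51$, takes $\Delta^{\Omega(1/\eps)}$ adjacency list queries.

Adding $r=n$ isolated edges increases the matching size by exactly $n$. So Theorem~\ref{thm:bounded} with $\gamma=1/2$ gives such an estimator with $\Delta^2(ps\log n)^{O(1)}$ queries. Since $\Delta\ge\log^4n$ and $\eps$ is small, the bound follows.
\end{proof}

\section{A Lower Bound for the Simulation}\label{sec:lb}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $F_0$ consist of $d$ disjoint stars with $d$ leaves each. To get $F_1$, choose a uniform perfect matching on the centers and a uniform leaf $l_u$ of each center $u$. For every matched pair $u,v$, replace the edges $\{u,l_u\},\{v,l_v\}$ by $\{u,v\},\{l_u,l_v\}$. The new edges take the places of the old ones in the adjacency lists and in the list from which edges are sampled. No degree changes.

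Fix the randomness of a query algorithm, including the indices of its edge samples, and run it on $F_0$. A query has a different answer on $F_1$ only if it or its answer involves a chosen leaf, or if it is a pair query on two matched centers. Each query does so with probability $O(1/d)$. Hence $\Omega(d)$ queries are needed.

The streaming algorithm samples $O(\sqrt d)$ edges in its first pass. Each sample joins a uniform center to a leaf with probability at least $1/3$. So in $F_1^{+r}$, the samples include two matched centers with probability at least $0.99$. The second pass estimates the degrees of the sampled endpoints within a factor of $2$, which identifies the centers among them. The third pass uses a single counter to add up all updates to pairs of these centers. The counter is positive exactly when two of them are adjacent.
\end{proof}

\begin{remark}[The hypotheses are needed]\label{rem:needed}
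\normalfont
\emph{Multiplicities.} If all final counts are $0$ or $1$, then $\sum_vd(v)^2$ can be estimated in one pass with $O^*(1)$ bits~\cite{AMS}. This distinguishes a matching with $m$ edges from the graph in which $4\sqrt m$ of its edges are replaced by a star, even after padding. A query algorithm needs $\Omega(\sqrt m)$ queries to find the modified part.

\emph{Padding.} Take a star with $m-2$ edges, and two more edges disjoint from it. Deciding whether these two edges share a vertex takes $\Omega(m)$ queries. A turnstile algorithm can sample a star edge in one pass. In a second pass it recovers the two edges that avoid its endpoints, using $O^*(1)$ bits.
\end{remark}

Both examples depend on a vanishing fraction of the edges. We leave open whether a polynomial simulation exists for insert-only streams of general graphs, for problems that tolerate changing a small fraction of the edges.

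\end{document}
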